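# The KP-I equation is globally well-posed in $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KP-I equation is globally well-posed for arbitrary real data in $L^2$, on the plane, on both cylinders and on every torus. The flow is also continuous on the energy space. On tori the result is sharp: the solution map is discontinuous in every negative Sobolev norm. As a corollary we solve KP-I in $L^2$ on the half-plane and in a channel with reflecting walls. The main step is to construct Jost solutions of the Lax operator for $L^2$ potentials and to show that their squared eigenfunctions generate commuting ordinary differential equations on $L^2$.

## 1. Introduction

We study the KP-I equation
$$(q_t+3(q^2)_x+q_{xxx})_x=3q_{yy}\tag{1}$$
on $M=M_x\times M_y$, where each factor is $\mathbb R$ or a circle of any length. Let $\mathcal H$ be the space of real functions in $L^2(M)$. If $M_x$ is a circle we also require, as usual, that $\int q\,dx=0$ for almost every $y$. A *solution* on an interval $I$ is a function $q\in C(I;\mathcal H)$ satisfying (1) in distributions. The energy and the energy space are
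$$H(q)=\int \tfrac12q_x^2+\tfrac32(\partial_x^{-1}q_y)^2-q^3,\qquad E=\{q\in\mathcal H:\ q_x,\ \partial_x^{-1}q_y\in L^2\}.$$

### Previous results

Mantzavinos and Fokas [MF] derived from the Lax pair a representation of solutions of (1) on a half-plane. They assume that a smooth decaying solution exists, and their construction of the eigenfunctions is formal. Rigorous inverse scattering on the plane was developed by Zhou [Zh] for small decaying data. For general data the Cauchy theory has rested on harmonic analysis.

For KP-II, where the right side of (1) has the opposite sign, Bourgain [B] proved global well-posedness in $L^2(\mathbb R^2)$ and $L^2(\mathbb T^2)$ in 1993. For KP-I, resonances rule out Picard iteration [MST1]. Global well-posedness was first proved in higher energy spaces [MST2, K, IK]. The best results known to me are these.

- **On $\mathbb R^2$:** global well-posedness in $E$, by Ionescu, Kenig and Tataru [IKT]. Local well-posedness holds in $H^{s,0}$ for $s>\frac12$, by Guo [G] and by Kinoshita, Sanwal and Schippa [KSS], and is unconditional for $s>\frac34$, by Guo and Molinet [GM]. Here $H^{s,0}$ has $s$ derivatives in $x$ and none in $y$.
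- **On $\mathbb R_x\times\mathbb T_y$:** global well-posedness in $E$, by Robert [Ro].
- **On $\mathbb T^2$:** local well-posedness in a Besov space strictly smaller than $E$, by Zhang [Z].

Well-posedness in $L^2$ has remained open; see [G]. In the negative direction, Carles [C] proved norm inflation in certain negative Sobolev spaces, and Radu [Ra] constructed non-unique singular solutions below $L^2$. On the half-plane, local well-posedness is known for the fifth-order KP-II equation [EGT].

### New results

**Theorem 1.** *For every $M$ there is a continuous map $\Phi:\mathbb R\times\mathcal H\to\mathcal H$, with $\Phi_0=\mathrm{id}$ and $\Phi_{t+s}=\Phi_t\Phi_s$, such that:*

*(a) for every $q\in\mathcal H$, the orbit $t\mapsto\Phi_tq$ is a solution of (1) with constant $L^2$ norm;*

*(b) every solution $u$ on an interval $I\ni0$ with $u_x\in L^1_{\rm loc}(I;L^\infty)$ satisfies $u(t)=\Phi_tu(0)$;*

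*(c) $\Phi$ restricts to a continuous map $\mathbb R\times E\to E$ and conserves $H$;*

*(d) on a torus, every orbit is precompact in $L^2$.*

On $\mathbb R^2$, on $\mathbb R_x\times\mathbb T_y$ and on the torus treated in [IK], a dense set of data is known to have global solutions as in (b) [IKT, Ro, IK]. There $\Phi$ is the unique continuous extension of the classical flow. For every $M$, Proposition 9 gives an intrinsic uniqueness class that contains all orbits.

**Theorem 2.** *On every torus there are smooth global solutions $q_k$, bounded in $L^2$, and a smooth $u\in\mathcal H$ with the following properties. The data $q_k(0)$ converge to $u$ weakly in $L^2$, and strongly in $H^{s,0}$ and $H^s$ for every $s<0$. But there are arbitrarily small $t>0$ for which $q_k(t)$ does not converge to $\Phi_tu$, even in distributions.*

So $L^2$ is the exact lower threshold for periodic KP-I. In contrast, periodic KP-II is well-posed below $L^2$ [HST].

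Next let $M_+$ be $\mathbb R\times(0,\infty)$ or $\mathbb R\times(0,\ell)$, with the wall condition $q_y=0$ on $\partial M_+$. A solution of this problem is a real $q\in C_tL^2(M_+)$ such that
$$\iiint q(\phi_{xt}+\phi_{xxxx}-3\phi_{yy})+3q^2\phi_{xx}=0$$
for all test functions $\phi$, smooth up to the boundary, with $\phi_y=0$ on $\partial M_+$.

**Corollary 3.** *The wall problem has a continuous global flow on real $L^2(M_+)$ with properties (a)–(c).*

I do not claim uniqueness among all solutions in $C_tL^2$, optimality of $L^2$ on noncompact domains, or any result for inhomogeneous boundary data.

### Method

The framework is the method of commuting flows of Killip and Vişan [KV], including the use of conserved quantities to control high frequencies [KV, KVZ]. As noted in [KSS], it had not been extended to the KP equations.

The obstacle is that, for $q\in L^2$, the linear approximation to the Jost solution can be unbounded because of both low and high frequencies. We exponentiate the low frequencies and treat the high frequencies linearly. For the latter we pair a local smoothing estimate with a maximal function estimate, in the manner of Kenig, Ponce and Vega [KPV], with $y$ as the time variable. The exponential cancels in the squared eigenfunction, which then gains a full $x$-derivative over $q$. The algebra of squared eigenfunctions and their potentials is classical; see [O]. The proofs use no earlier well-posedness theorem.

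### Notation

We write $\|\cdot\|$ for the $L^2$ norm and $\langle f,g\rangle=\int fg$ for the bilinear pairing. The transpose with respect to it is denoted by $^T$. Frequencies are $(\xi,\eta)$, and $\tau=\eta/\xi$. Integrals over frequencies use Plancherel measure, so they are sums in periodic directions. We identify multipliers with their symbols.

Let $P_R$ be the Fourier projection onto
$$\Omega_R=\{0<|\xi|\le R,\ |\tau|\le R\},\qquad R\ge1.$$
This set has measure $O_M(R^3)$, so $P_R$ maps $L^1$ to $L^2$. Also $P_R\to\mathrm{id}$ strongly on $\mathcal H$. Put
$$\Lambda=\xi^2+3\tau^2,\qquad X(q)=\partial_x(\Lambda q-3q^2),\qquad \|q\|_E^2=\|q\|^2+\langle q,\Lambda q\rangle .$$
The map $P_RX:\mathcal H\to\mathcal H$ is continuous. Taking Fourier transforms in (1), we see that $q\in C(I;\mathcal H)$ is a solution if and only if
$$\partial_tP_Rq=P_RX(q)\quad\text{for every }R.\tag{2}$$

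## 2. A linear estimate

In §§2–3 functions are complex-valued, all periods of $M$ are at least $1$, and constants do not depend on $M$.

The Lax operator of (1) is $-i\partial_y+\partial_x^2+q$. Conjugating it by $e^{-x-iy}$ gives $D+q$, where
$$D=-i\partial_y+\partial_x^2-2\partial_x\quad\text{has symbol}\quad p=\eta-\xi^2-2i\xi .$$
This is the spectral problem of [MF] at $k=i$. The symbol $p$ vanishes only at the origin. Define the multipliers
$$\Pi=\mathbf 1_{\{|\xi|<1,\ |\eta|<3\}},\qquad B=\frac{1-\Pi}{p},\qquad A=\frac{i\xi}{p}=\frac{-1}{2+i(\tau-\xi)},$$
with $A=0$ where $\xi=0$. Then $|A|\le\frac12$, $DA=\partial_x$ and $D^TA^T=-\partial_x$.

We use the Banach spaces
$$F=L^2+L^1_xL^2_y,\qquad S=L^2\cap L^\infty_xL^2_y,\qquad W=\{m\in L^2_xL^\infty_y:\ m,m_x\in S\}.$$
Hölder's inequality gives
$$\|um\|_{L^1}+\|um\|_F\lesssim\|u\|\,\|m\|_W,\qquad \|um\|\lesssim\|u\|_S\|m\|_W.\tag{3}$$
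By Bernstein's inequality, $\Pi$ maps $F$ to $L^2$. Moreover, the $L^2$ norm of a function in $\Pi L^2$ controls the $W\cap L^\infty$ norm of the function and of each of its derivatives.

**Lemma 4.** *$B$ and $B^T$ are bounded from $F$ to $W$.*

*Proof.* By the reflection $(x,y)\mapsto(-x,-y)$ it suffices to treat $B$.

Call a multiplier *good* if, for each fixed $\eta$, it maps $L^1_x+L^2_x$ to $L^2_x\cap L^\infty_x$, uniformly in $\eta$. By Plancherel in $y$ and Minkowski's inequality, a good multiplier maps $F$ to $S$. Symbols that are $O((1+\xi^2)^{-1})$ are good. So are symbols whose kernel in $x$, on the line, is $O(e^{-|x|})$.

For $|\eta|<3$, both $B$ and $i\xi B-(1+i\xi)^{-1}$ are $O((1+\xi^2)^{-1})$. Hence $B$ and $\partial_xB$ are good in this range. The $L^2_xL^\infty_y$ bound follows from Bernstein's inequality in $y$.

Now restrict to $|\eta|\ge3$ and put $\lambda=|\eta-1|^{1/2}$. The kernel of $(\partial_x^2-2\partial_x+\eta)^{-1}$ on the line is
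$$K_\eta(s)=-\mathbf 1_{s<0}\,e^s\,\frac{\sin\lambda s}{\lambda}\quad(\eta\ge3),\qquad K_\eta(s)=-\frac{e^{s-\lambda|s|}}{2\lambda}\quad(\eta\le-3).$$
Since $|K_\eta|+|K_\eta'|\lesssim e^{-|s|}$, both $B$ and $\partial_xB$ are good here too.

It remains to prove the $L^2_xL^\infty_y$ bound. Let $T_s$ be the multiplier $\mathbf 1_{|\eta|\ge3}K_\eta(s)$ on $L^2(M_y)$. We claim that
$$\int_{\mathbb R}e^{|s|}\,\|T_sh\|_{L^\infty_y}^2\,ds\lesssim\|h\|_{L^2_y}^2.\tag{4}$$
This suffices, because $Bf(x,\cdot)=\int_{\mathbb R}T_sf(x-s,\cdot)\,ds$. For $f\in L^2$, apply Cauchy–Schwarz in $s$ and integrate in $x$. For $f\in L^1_xL^2_y$, apply Minkowski's inequality in $x'=x-s$. If $M_x$ is a circle, the weight in (4) lets us sum over the periods.

The part of (4) with $\eta\le-3$ follows from Cauchy–Schwarz in $\eta$, since $\int e^{|s|}|K_\eta(s)|^2ds\lesssim|\eta|^{-3/2}$.

For $\eta\ge3$, take a real $\chi\in C_c^\infty(\frac12,2)$ with $\sum_{N=1,2,4,\dots}\chi(\lambda/N)=1$ for $\lambda\ge1$, and set
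$$U_Nh(s,y)=\int_{\eta>1}e^{i\eta y+i\lambda s}\,\lambda^{-1}\chi(\lambda/N)\,\hat h(\eta)\,d\eta .$$
It is enough to show that
$$\|U_Nh\|_{L^2_s([0,1];L^\infty_y)}\lesssim N^{-1/4}\|h\|.\tag{5}$$
Indeed, a factor $\mathbf 1_{\eta\ge3}e^{i\lambda s_0}$ can be absorbed into $\hat h$, so (5) then holds on every unit interval. We sum in $N$, and the factor $e^{-|s|}$ in $K_\eta$ lets us sum over the intervals.

If $M_y=\mathbb R$, the kernel of $U_NU_N^*$ is a constant multiple of
$$k_N(s,y)=e^{iy}\int e^{i(N^2\sigma^2y+N\sigma s)}\chi(\sigma)^2\,\frac{d\sigma}{\sigma}.$$
Let $|s|\le1$. If $\frac12N|y|\le|s|\le8N|y|$, then $|y|\le2$, and van der Corput's lemma gives $|k_N|\lesssim(N|s|)^{-1/2}$. Otherwise integration by parts gives $|k_N|\lesssim(1+N|s|+N^2|y|)^{-2}$. In both cases
$$|k_N(s,y)|\lesssim(N|s|)^{-1/2}(1+|y|)^{-3/2}.$$
If $M_y$ is a circle, the kernel is the periodization of $k_N$ in $y$, and is again $O((N|s|)^{-1/2})$. By Young's inequality, $U_NU_N^*:L^2_sL^1_y\to L^2_sL^\infty_y$ has norm $O(N^{-1/2})$. This proves (5). ∎

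## 3. Squared eigenfunctions for $L^2$ potentials

We look for solutions of $(D+q)\mu=0$ and $(D^T+q)\mu^*=0$ of the form
$$\mu=e^w(1+m),\qquad \mu^*=e^{-w}(1+n).$$
The function $w$ has low frequencies and may be unbounded. Only $v=w_x$ and $Dw$ enter the equations for $m$ and $n$.

The unknowns are $f\in F$, which stands for $Dw+Dm$, and $n\in W$. Set
$$m=Bf,\quad v=A\Pi f,\quad V=q+\Pi f+v^2,\quad a=1+m,\quad b=1+n,$$
$$g=m_x+va=Af+vm,\qquad Z=v^2+Vm+2vm_x .$$
We solve
$$f=-q-Z,\tag{6}$$
$$n=B^T\big(2(vb)_x-Vb\big)-\Pi\big(2A^T(bg)+m+mn\big).\tag{7}$$

By Lemma 4 and (3), $V\in L^2$, $g\in S$ and $Z\in F\cap L^1$ are continuous polynomials in $(q,f)\in L^2\times F$, and $Z$ vanishes to second order. So for small $\|q\|$, (6) has a unique small solution by contraction. The right side of (7) is then an affine map of $n\in W$, whose constant term and linear part both have norm $O(\|q\|)$.

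Hence there is an absolute constant $\delta>0$ such that $f$ and $n$ are holomorphic functions of $q$ on $\{\|q\|<\delta\}$, with $\|f\|_F+\|n\|_W\lesssim\|q\|$. Define
$$r(q)=ab-1=m+n+mn,\qquad \beta(q)=\int Z .$$
The second inequality in (3) gives the central fact:
$$q\mapsto r(q)\ \text{ and }\ q\mapsto\partial_xr(q)\ \text{ are bounded holomorphic maps into }L^2.\tag{8}$$

The construction commutes with translations and with the map $q(x,y)\mapsto\overline{q(x,-y)}$. A function lies in $H^\infty=\bigcap_sH^s$ exactly when its translates depend smoothly in $L^2$ on the translation. So if $q\in H^\infty$, then $m,n,v\in H^\infty$. The same holds for their derivatives with respect to $q$ in directions belonging to $H^\infty$.

**Proposition 5.** *Let $\mathcal L=D+2v\partial_x+V$. If $\delta$ is small enough, the following hold for $\|q\|<\delta$.*

*(i) If $q\in H^\infty$, then $\mathcal La=0$ and $\mathcal L^Tb=0$.*

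*(ii) $r=-2A^T(bg)$.*

*(iii) $d\beta(q)[\dot q]=\langle r(q),\dot q\rangle$.*

*(iv) $r=r^{(1)}+r^{(2)}+r^{(\ge3)}$, where*
$$r^{(1)}=2A^TAq,\qquad r^{(2)}=2A^T\big[r^{(1)}Aq+A\big((Aq)^2\big)\big],\qquad \big\|\widehat{r^{(\ge3)}}\big\|_{L^\infty}\lesssim\|q\|^3 .$$
*Moreover $\beta(q)=\frac12\langle q,r^{(1)}\rangle+O(\|q\|^3)$.*

*Proof.* By continuity we may take $q,\dot q\in H^\infty$.

*(i) and (ii).* Since $Dm=(1-\Pi)f$, we have $\mathcal La=f+q+Z=0$. Put
$$e=\mathcal L^Tb=D^Tn-2(vb)_x+Vb\in H^\infty .$$
The Leibniz rule gives $a\mathcal L^Tb-b\mathcal La=D^T(ab)-2(bg)_x$, that is,
$$ae=D^T\big(r+2A^T(bg)\big).\tag{9}$$
Applying $1-\Pi$ and $\Pi$ to (7) gives, respectively,
$$(1-\Pi)e=0,\qquad \Pi\big(r+2A^T(bg)\big)=0 .$$
By (9), $\Pi(ae)=0$. Therefore $e=\Pi e=-\Pi(me)$, and (3) gives $\|e\|\lesssim\delta\|e\|$. So $e=0$. The symbol of $D^T$ does not vanish on the support of $1-\Pi$, so (9) now gives the remaining part of (ii).

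*(iii).* Dots denote derivatives in the direction $\dot q$. Put $z=\dot q+\Pi\dot f$. Differentiating $\mathcal La=0$ and the definition of $Z$ gives
$$\mathcal L\dot m=-(2\dot vg+za),\qquad \dot Z=2\dot vg+zm+V\dot m+2v\dot m_x .$$
Since $\mathcal L^T1=-\mathcal L^Tn$,
$$\int (V\dot m+2v\dot m_x)=\langle\dot m,\mathcal L^T1\rangle=-\langle\mathcal L\dot m,n\rangle=\langle2\dot vg+za,n\rangle .$$
Hence $\dot\beta=2\langle\dot v,bg\rangle+\langle z,r\rangle$. By (ii) and $\dot v=A\Pi\dot f$, the first term equals $-\langle\Pi\dot f,r\rangle$. This proves (iii).

*(iv).* By (ii) and (6),
$$r=2A^TAq+2A^T(AZ-vm-ng).$$
By (3), $Z$, $vm$ and $ng$ are bounded holomorphic maps into $L^1$ that vanish to second order. By Cauchy's estimates, their Taylor remainders after degree two are $O(\|q\|^3)$ in $L^1$. As $A$ has a bounded symbol, this gives $r^{(1)}$ and the bound on $r^{(\ge3)}$.

To compute $r^{(2)}$, let subscripts denote homogeneous degree in $q$. We have $g_1=\partial_xm_1+v_1=-Aq$ and $V_1=(1-\Pi)q=-Dm_1$. Thus
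$$f_2=-v_1^2+m_1Dm_1-2v_1\partial_xm_1=-g_1^2+\tfrac12D(m_1^2).$$
It follows that $g_2=Af_2+v_1m_1=-A(g_1^2)+m_1g_1$, and so $(bg)_2=r^{(1)}g_1-A(g_1^2)$. Now apply (ii). The expansion of $\beta$ follows from (iii) and $\beta(0)=0$. ∎

## 4. Commuting flows

Now let $M$ be arbitrary. Fix $K>0$ and let $\mathcal B=\{q\in\mathcal H:\|q\|<K\}$. The function
$$q^\kappa(x,y)=\kappa^{-2}q(x/\kappa,y/\kappa^2)$$
lives on a dilate of $M$ and has norm $\kappa^{-1/2}\|q\|$. We always take $\kappa$ so large that the dilated periods are at least $1$ and $K\kappa^{-1/2}<\delta/2$. Define
$$r_\kappa(q)(x,y)=r(q^\kappa)(\kappa x,\kappa^2y),\qquad \rho_\kappa=\operatorname{Re}r_\kappa,\qquad \beta_\kappa(q)=\kappa^{-1}\operatorname{Re}\beta(q^\kappa).$$
By Proposition 5(ii) and (iii), $\rho_\kappa(q)$ belongs to $\mathcal H$ and is the gradient of $\beta_\kappa$.

**Lemma 6.** *For $q\in\mathcal B$, we have $\langle q,\partial_x\rho_\kappa\rangle=0$ and $\langle\rho_\kappa,\partial_x\rho_{\kappa'}\rangle=0$.*

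*Proof.* By (8) we may assume $q\in H^\infty$. The first identity expresses the translation invariance of $\beta_\kappa$. The second is trivial if $\kappa=\kappa'$. Otherwise, by analyticity along rays, it suffices to prove it when $\|q\|$ is small in terms of $\kappa$ and $\kappa'$.

We first build the eigenfunctions on the covering space $\mathbb R^2$. In the setting of §3, the identity $Dv=\partial_x\Pi f$ is the compatibility condition for
$$w_x=v,\qquad -iw_y=\Pi f-v_x+2v .$$
A solution $w$ satisfies $Dw=\Pi f$, so $e^{-w}(D+q)e^w=\mathcal L$. Using Proposition 5(i) and rescaling, we obtain $\psi=e^\Theta a$ and $\psi^*=e^{-\Theta}b$ with
$$(-i\partial_y+\partial_x^2+q)\psi=0,\qquad(i\partial_y+\partial_x^2+q)\psi^*=0,\qquad\psi\psi^*=1+r_\kappa .$$
Here $a-1$, $b-1$, $\Theta_x+\kappa$ and $\Theta_y+i\kappa^2$ belong to $H^\infty(M)$, and $\|\Theta_x+\kappa\|_{L^\infty}\lesssim\kappa^{1/2}\|q\|$. Since $q$ is real, $(\overline{\psi^*},\overline\psi)$ solves the same two equations. This second pair has phase $-\overline\Theta$ and product $1+\overline{r_\kappa}$.

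Take either pair for $\kappa$ and either pair for $\kappa'$. Call them $(\psi_j,\psi_j^*)$, $j=1,2$, with products $1+r_j$. It suffices to show that $\langle r_1,\partial_xr_2\rangle=0$. After relabelling, $\Theta=\Theta_1-\Theta_2$ satisfies $\Theta_x=d+u$, where $d=|\kappa\pm\kappa'|>0$, $u\in H^\infty(M)$ and $\|u\|_{L^\infty}\le d/2$.

Put $U_{jk}=\psi_j\psi_k^*$ and $J_{jk}=\psi_k^*\partial_x\psi_j-\psi_j\partial_x\psi_k^*$. The equations give $i\partial_yU_{jk}=\partial_xJ_{jk}$. As $x\to-\infty$, $U_{12}$, $J_{12}$ and their derivatives decay exponentially, locally uniformly in $y$. So $\Gamma=\int_{-\infty}^xU_{12}\,dx'$ satisfies $\Gamma_x=U_{12}$ and $i\Gamma_y=J_{12}$. Therefore
$$U_{22}\partial_xU_{11}-U_{11}\partial_xU_{22}=J_{12}U_{21}-U_{12}J_{21}=i\partial_y(\Gamma U_{21})-\partial_x(\Gamma J_{21}).\tag{10}$$
Next,
$$e^{-\Theta}\Gamma-\frac1d=\int_0^\infty\exp\Big(-\int_{x-s}^x(d+u)\,dx'\Big)\Big(a_1b_2-1-\frac ud\Big)(x-s,y)\,ds .$$
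The exponential has modulus at most $e^{-ds/2}$, so the right side defines a function in $L^2(M)\cap L^\infty(M)$. Hence $\Gamma U_{21}$ and $\Gamma J_{21}$ are functions on $M$, each equal to a constant plus an $L^2$ function.

By (10), the integrable function $r_2\partial_xr_1-r_1\partial_xr_2$ is the divergence of an $L^2$ vector field on $M$. Test this identity against dilates of a fixed cutoff in the noncompact variables. There are at most two such variables, so the gradients of the cutoffs are bounded in $L^2$ and tend weakly to zero. Thus the integral of $r_2\partial_xr_1-r_1\partial_xr_2$ vanishes. ∎

Define
$$H_\kappa(q)=2\kappa^2\|q\|^2-8\kappa^4\beta_\kappa(q),\qquad Y_\kappa(q)=-8\kappa^4\partial_x\rho_\kappa(q),\qquad X_\kappa(q)=4\kappa^2q_x+Y_\kappa(q).$$
By (8) and Cauchy's estimates, $Y_\kappa$ is a smooth, bounded, Lipschitz vector field on $\mathcal B$. Its flow conserves $\|q\|$ by Lemma 6. So it has a global smooth flow $G^\kappa_t$ on $\mathcal B$, which commutes with translations.

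Differentiate the second identity of Lemma 6 with respect to $q$. The Hessians $d\rho_\kappa$ and $d\rho_{\kappa'}$ are symmetric, so we get
$$d\rho_\kappa[\partial_x\rho_{\kappa'}]=d\rho_{\kappa'}[\partial_x\rho_\kappa].$$
This says that $Y_\kappa$ and $Y_{\kappa'}$ have zero Lie bracket, so their flows commute. Set
$$(\Phi_t^\kappa q)(x,y)=(G_t^\kappa q)(x+4\kappa^2t,y).$$
These flows are jointly continuous in $(t,q)$ and commute with each other. They conserve $\|q\|$ and every $H_{\kappa'}$, and they satisfy
$$\partial_tP_R\Phi^\kappa_tq=P_RX_\kappa(\Phi^\kappa_tq).\tag{11}$$

## 5. The limit $\kappa\to\infty$

Call a set $Q\subset\mathcal B$ *tight* if $\sup_{q\in Q}\|(1-P_R)q\|\to0$ as $R\to\infty$. Precompact sets are tight. Write
$$4\kappa^2q-8\kappa^4\rho_\kappa(q)=\Lambda_\kappa q-\mathcal N_\kappa(q),$$
where $\Lambda_\kappa q$ is the part linear in $q$. Thus $X_\kappa=\partial_x(\Lambda_\kappa q-\mathcal N_\kappa)$.

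**Lemma 7.**

*(i) The symbol $\Lambda_\kappa$ is comparable to $\min(\Lambda,\kappa^2)$, and tends to $\Lambda$ uniformly on each $\Omega_R$.*

*(ii) $H_\kappa(q)=\frac12\langle q,\Lambda_\kappa q\rangle+O(\kappa^{3/2}K^3)$ on $\mathcal B$.*

*(iii) $\widehat{\mathcal N_\kappa(q)}$ is bounded in $L^\infty$, uniformly in $\kappa$ and $q\in\mathcal B$. It tends to $3\widehat{q^2}$ in $L^\infty(\Omega_R)$, uniformly for $q$ in any tight set.*

*In particular, $P_RX_\kappa\to P_RX$ in $L^2$, uniformly on tight sets.*

*Proof.* Let $\operatorname{avg}$ denote the average over $s\in[\tau-|\xi|,\tau+|\xi|]$. The symbol of $2A^TA$ is
$$\frac{2}{(2+i(\tau-\xi))(2+i(\tau+\xi))}=\operatorname{avg}\frac2{(2+is)^2}.$$
It is even in $(\xi,\eta)$. Taking real parts and rescaling gives
$$\Lambda_\kappa=4\kappa^2\operatorname{avg}\theta(s/\kappa),\qquad\theta(s)=\frac{s^2(12+s^2)}{(4+s^2)^2}.$$
The function $\theta$ is comparable to $\min(s^2,1)$ and equals $\frac34s^2+O(s^4)$. Also $\operatorname{avg}3s^2=\Lambda$, and $|s|\ge|\tau|+|\xi|/2$ on a quarter of the interval. This proves (i).

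Part (ii) follows from Proposition 5(iv), since $\kappa^3\|q^\kappa\|^3\le\kappa^{3/2}K^3$.

For (iii), rescaling multiplies the supremum of a Fourier transform by $\kappa^{-3}$. So the contribution of $r^{(\ge3)}$ to $\widehat{\mathcal N_\kappa}$ is $O(\kappa^4\kappa^{-3}\|q^\kappa\|^3)=O(\kappa^{-1/2}K^3)$. The quadratic part of $\mathcal N_\kappa$ is
$$16\operatorname{Re}A_\kappa^T\Big[2(A_\kappa^TA_\kappa q)(A_\kappa q)+A_\kappa\big((A_\kappa q)^2\big)\Big],\qquad A_\kappa=\frac{-1}{2+i(\tau-\xi)/\kappa}.$$
The symbols $A_\kappa$ and $A^T_\kappa$ are bounded by $\frac12$ and tend to $-\frac12$ uniformly on each $\Omega_R$. Hence $A_\kappa q\to-q/2$ and $A_\kappa^TA_\kappa q\to q/4$ in $L^2$, uniformly on tight sets. The two products therefore converge in $L^1$, and their Fourier transforms converge uniformly. The limiting coefficient of $q^2$ is $16\cdot(-\frac12)(-\frac14-\frac18)=3$. ∎

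**Lemma 8.** *Let $Q$ be tight, and let $Q^*$ be the set of all images of points of $Q$ under finite compositions of the maps $\Phi_t^\kappa$, with $t$ and $\kappa$ varying. Then $Q^*$ is tight.*

*Proof.* By Lemma 7(i), a subset of $\mathcal B$ is tight if and only if $\kappa^{-2}\langle q,\Lambda_\kappa q\rangle\to0$ uniformly on it. By Lemma 7(ii), this is equivalent to $\kappa^{-2}H_\kappa\to0$ uniformly on it. Every $H_\kappa$ is conserved by all the flows. ∎

**Construction of $\Phi$, and proof of Theorem 1(a) and (d).** Let $Q$ be tight and $q\in Q$. Put $u(s)=\Phi_s^\kappa\Phi^{\kappa'}_{t-s}q\in Q^*$. By commutativity and (11),
$$\partial_sP_Ru=P_R(X_\kappa-X_{\kappa'})(u).$$
Integrating from $0$ to $t$ gives
$$\|\Phi^\kappa_tq-\Phi^{\kappa'}_tq\|\le2\sup_{u\in Q^*}\|(1-P_R)u\|+|t|\sup_{u\in Q^*}\|P_R(X_\kappa-X_{\kappa'})(u)\|.\tag{12}$$
Let first $\kappa,\kappa'\to\infty$ and then $R\to\infty$. By Lemmas 7 and 8, the limit
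$$\Phi_tq=\lim_{\kappa\to\infty}\Phi_t^\kappa q$$
exists in $L^2$, uniformly for $t$ bounded and $q\in Q$. It does not depend on $K$, so it is defined on all of $\mathcal H$, and it conserves the norm.

A convergent sequence together with its limit is a tight set, so $\Phi$ is jointly continuous. The identity $\Phi^\kappa_{t+s}q=\Phi^\kappa_t\Phi_s^\kappa q$ passes to the limit, because the convergence is uniform on $\{q\}^*$. Passing to the limit in the integrated form of (11) gives (2). This proves (a).

Each orbit lies in the closure of the tight set $\{q\}^*$. On a torus $P_R$ has finite rank, so tight sets are precompact. This proves (d). ∎

## 6. Uniqueness

**Proof of Theorem 1(b).** This is a standard weak–strong argument. Let $u$ be as in (b), and let $q$ be any solution on $I$ with $q(0)=u(0)$. Let $J$ be convolution with an even, real Schwartz approximate identity whose Fourier transform has compact support. When we differentiate using (2), the linear terms cancel:
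$$\partial_t\langle P_RJq,P_Ru\rangle=3\langle q^2,\partial_xP_RJu\rangle+3\langle u^2,\partial_xP_RJq\rangle .$$
Integrate in time and let $R\to\infty$. This removes $P_R$, because $\partial_xJ$ maps $L^2$ to $L^\infty$. The last term then equals $-6\langle uu_x,Jq\rangle$. Now let $J$ tend to the identity. Since $u_x\in L^1_tL^\infty$ locally in time, dominated convergence gives
$$\langle q(t),u(t)\rangle-\|u(0)\|^2=\int_0^t\!\!\int(3q^2-6qu)\,u_x .$$
We have $\int u^2u_x=0$ for almost every $t$. So the choice $q=u$ shows that $\|u(t)\|$ is constant. The choice $q(t)=\Phi_tu(0)$ then gives
$$\|q(t)-u(t)\|^2=-6\int_0^t\!\!\int(q-u)^2u_x .$$
By Gronwall's inequality $q=u$. ∎

The next statement identifies the orbits of $\Phi$ without reference to regular solutions. They are the solutions that remain solutions under the symmetries $\Phi^\kappa$.

**Proposition 9.** *A solution $q$ on $[0,T]$ equals $\Phi_tq(0)$ if and only if $t\mapsto\Phi_s^\kappa q(t)$ is a solution for every $s$ and every sufficiently large $\kappa$.*

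*Proof.* The condition is necessary because $\Phi_t$, as a limit of the $\Phi_t^{\kappa'}$, commutes with $\Phi^\kappa_s$.

Conversely, assume the condition. The set $Q=q([0,T])$ is compact, hence tight. The function $(s,t)\mapsto P_R\Phi^\kappa_sq(t)$ has continuous partial derivatives, given by $P_RX_\kappa$ and $P_RX$ evaluated at $\Phi^\kappa_sq(t)$. Apply the argument for (12) to $u(s)=\Phi^\kappa_sq(t-s)$, with $X$ in place of $X_{\kappa'}$. It gives $\Phi^\kappa_tq(0)\to q(t)$. ∎

## 7. The energy space and the wall problem

**Proof of Theorem 1(c).** Since $\Omega_R$ has measure $O(R^3)$, the function $(1+\Lambda)^{-3/10}$ is in $L^6(\{\xi\ne0\})$. The Hausdorff–Young and Hölder inequalities give
$$\|q\|_{L^3}\lesssim\|(1+\Lambda)^{3/10}q\|\le\|q\|^{2/5}\|q\|_E^{3/5}.\tag{13}$$
So upper bounds on $H(q)$ and $\|q\|$ bound $\|q\|_E$. Consequently $H$, set equal to $+\infty$ outside $E$, is lower semicontinuous on $\mathcal H$.

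Let $q\in\mathcal B\cap E\cap H^\infty$. By the translation argument of §3, $G^\kappa_tq$ and $\rho_\kappa(G^\kappa_tq)$ are continuous in $t$ with values in $H^\infty$. Since $\|\partial_x\rho\|_E\lesssim\|\rho\|_{H^2}$, the curve $t\mapsto G_t^\kappa q$ is $C^1$ in $E$. At any point $u$ of this curve, Lemma 6 gives
$$\langle\Lambda_{\kappa'}u-\mathcal N_{\kappa'}(u),Y_\kappa(u)\rangle=0 .$$
Let $\kappa'\to\infty$. We have $u,Y_\kappa(u)\in E$ and $\widehat{Y_\kappa(u)}\in L^1$. By Lemma 7 and dominated convergence,
$$dH(u)[Y_\kappa(u)]=\langle\Lambda u-3u^2,Y_\kappa(u)\rangle=0.$$
Thus $H(\Phi^\kappa_tq)=H(q)$.

Lower semicontinuity now gives $H(\Phi_tq)\le H(q)$, first for these $q$ and then, by density, for all $q\in E$. Applying this inequality to $\Phi_{-t}$ gives equality.

Finally, let $(t_j,q_j)\to(t,q)$ in $\mathbb R\times E$. The sequence $\Phi_{t_j}q_j$ is bounded in $E$ and converges to $\Phi_tq$ in $L^2$. It therefore converges weakly in $E$ and, by (13), strongly in $L^3$. Conservation of $H$ shows that the $E$ norms converge, so the convergence is strong in $E$. ∎

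**Proof of Corollary 3.** Extend functions on $M_+$ evenly in $y$, and $2\ell$-periodically in the case of the channel. This is a bijection between solutions of the wall problem and even solutions on $M$. Indeed, the even part of a test function on $M$ satisfies $\phi_y=0$ on the walls. Conversely, the even extension of a test function for the wall problem is $C^2$ in $y$, and so is admissible on $M$ by mollification.

The construction of §3 commutes with $q(x,y)\mapsto\overline{q(x,-y)}$. Hence $\rho_\kappa$, $\Phi^\kappa_t$ and $\Phi_t$ commute with reflection in $y$. Restricting $\Phi$ to even functions proves the corollary. ∎

## 8. Sharpness on tori

We prove Theorem 2 using exact travelling waves in which a long wave is resonantly coupled to a very short one. The short wave tends weakly to zero, but it still forces the long wave in the limit.

By scaling, assume the $x$-period is $2\pi$. For each large integer $k$, choose $N>0$ such that $N^2$ is a frequency of $M_y$ and $N^2=k^2+O(1)$. Then $N-k\to0$. We consider functions
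$$q(x,y)=Q(x,kx+N^2y),$$
where $Q(x,\vartheta)$ is real on $(\mathbb R/2\pi\mathbb Z)^2$. In this section integrals and norms use probability measure, which this substitution preserves. The mode $e^{i(jx+l\vartheta)}$ has $\xi=j+lk$ and $\eta=lN^2$. We allow only modes with $\xi\neq0$.

**The symbol.** Put
$$\sigma_k(j,l)=\xi^2+3\tau^2-4N\tau,\qquad\|Q\|_{(k)}^2=\sum(1+\sigma_k)|\hat Q|^2 .$$
The symbol $\sigma_k$ is even, and $\sigma_k(j,0)=j^2$. For $l=1$,
$$\sigma_k(j,1)=(\xi-N)^2\Big(1+\frac{2N}\xi+\frac{3N^2}{\xi^2}\Big)\ge\tfrac23(j+k-N)^2,$$
and $\sigma_k(j,1)\to6j^2$ for each fixed $j$. The inequality of arithmetic and geometric means gives $\xi^2+3\tau^2\ge4|\tau||\xi\tau|^{1/2}=4N|\tau||l|^{1/2}$. So for $|l|\ge2$,
$$\sigma_k\ge(1-2^{-1/2})(\xi^2+3\tau^2)\gtrsim\xi^2+|l|N^2 .$$
It follows that $\sum(1+\sigma_k)^{-9/5}$ is bounded in $k$, and that the part of this sum with $|l|\ge2$ tends to zero. Let $Q^{\ge2}$ be the part of $Q$ with $|l|\ge2$. As in (13),
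$$\|Q\|_{L^3}\lesssim\|Q\|^{2/5}\|Q\|_{(k)}^{3/5},\qquad\|Q^{\ge2}\|_{L^3}=o(1)\,\|Q\|_{(k)}.\tag{14}$$

**Travelling waves.** Minimize
$$\mathcal F_k(Q)=\tfrac12\sum\sigma_k|\hat Q|^2-\int Q^3\qquad\text{subject to}\qquad\int Q^2=\tfrac15 .$$
By (14), $\mathcal F_k$ is coercive on this set, uniformly in $k$. For fixed $k$ we have $1+\sigma_k\gtrsim_k1+|j|+|l|$, so bounded sets for $\|\cdot\|_{(k)}$ are precompact in $L^2$ and $L^3$. Hence a minimizer $Q_k$ exists.

As a competitor take $Q=\varepsilon\cos x+2\alpha(1+\varepsilon\cos x)\cos\vartheta$, with $\alpha>0$ determined by the constraint. Then
$$\lim_{k\to\infty}\mathcal F_k(Q)=\varepsilon^2\big(\tfrac14+3\alpha^2-6\alpha^2\big).$$
Since $\alpha^2\to\frac1{10}$ as $\varepsilon\to0$, this is negative for small $\varepsilon>0$. Thus
$$\limsup_{k\to\infty}\mathcal F_k(Q_k)<0,\qquad\sup_k\|Q_k\|_{(k)}<\infty .\tag{15}$$

The Euler–Lagrange equation is
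$$(\sigma_k+c_k)\hat Q_k=3\widehat{Q_k^2}\qquad(\xi\ne0).\tag{16}$$
Pairing it with $Q_k$ shows that the real numbers $c_k$ are bounded.

Each $Q_k$ is smooth. Indeed, $\sum(1+\sigma_k)^{-2}<\infty$, so Hausdorff–Young gives $Q_k\in L^4$. By (16), $(1+\sigma_k)\hat Q_k\in\ell^2$, and hence $\hat Q_k\in\ell^1$. Each further use of (16) gains a factor $1+|j|+|l|$ in the weighted $\ell^1$ algebras.

By (16) and (2),
$$q_k(x,y,t)=Q_k\big(x-c_kt,\ k(x-c_kt)+N^2(y+4Nt)\big)$$
is a smooth global solution of (1).

**The limit.** By (14) and (15),
$$Q_k=u_k(x)+2\operatorname{Re}\big(\varphi_k(x)e^{i\vartheta}\big)+o_{L^3}(1),$$
with $u_k$ and $\varphi_k$ bounded in $H^1$. Pass to a subsequence along which $c_k\to c$, and $u_k\to u$, $\varphi_k\to\varphi$ uniformly and weakly in $H^1$. The modes $l=0$ and $l=1$ of (16) give
$$-u''+cu-3u^2=6|\varphi|^2+\text{const},\qquad-6\varphi''+c\varphi=6u\varphi .\tag{17}$$
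In particular, $u$ and $\varphi$ are smooth. We also have $\int u=0$ and $\|u\|^2\le\frac15$, and (15) gives
$$\int\big(\tfrac12u_x^2-u^3\big)<6\int u|\varphi|^2 .\tag{18}$$

The left side of (18) is nonnegative. To see this, use Cauchy–Schwarz, the inequality $j-1\le j^2/4$, and $\|u\|\le\|u_x\|$:
$$\int u^3=6\operatorname{Re}\sum_{j,j'\ge1}\hat u_j\hat u_{j'}\overline{\hat u_{j+j'}}\le3\|u\|^2\Big(\sum_{j\ge2}(j-1)|\hat u_j|^2\Big)^{1/2}\le\frac3{\sqrt{40}}\|u_x\|^2\le\frac12\|u_x\|^2 .$$
So $\int u|\varphi|^2>0$. Since $u$ has mean zero, $|\varphi|^2$ is not constant.

Put $U(x,t)=u(x-ct)$. The term of $q_k$ containing $\varphi_k$ oscillates with $x$-frequency $k$. So for every $t$, $q_k(t)\to U(t)$ weakly in $L^2$, and strongly in $H^{s,0}$ and $H^s$ for all $s<0$. By (17),
$$(U_t+3(U^2)_x+U_{xxx})_x=-6\,(|\varphi|^2)''(x-ct),$$
which does not vanish identically at any time. Hence $U$ is not a solution on any time interval. By Theorem 1(a), $U(t)\ne\Phi_tu$ for arbitrarily small $t>0$. This proves Theorem 2. ∎
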